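\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\hh}{\mathbb H}
\newcommand{\cald}{\mathcal D}
\newcommand{\cala}{\mathcal A}
\newcommand{\calz}{\mathcal Z}
\newcommand{\calj}{\mathcal J}
\newcommand{\bw}{\mathbf w}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\symp}{\operatorname{Symp}}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Symplectic mapping class groups of K3 surfaces and Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
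The smooth rational curves on a K3 surface are Lagrangian for the real part
of the holomorphic 2-form. We show that their Dehn twists satisfy only the
Artin relations. It follows that the symplectic monodromy of the moduli space
of marked $\kappa$-polarized K3 surfaces is injective for a large family of
K\"ahler classes $\kappa$, and that its image surjects onto a free group of
infinite rank whenever $\kappa$ is orthogonal to infinitely many roots.
\end{abstract}

\maketitle

\section{Main result}

Let $(X,\omega)$ be a K\"ahler K3 surface, and let $\kappa=[\omega]$. Put
\begin{gather*}
K(X,\omega)=\ker\,[\pi_0\symp(X,\omega)\to\pi_0\diff(X)],\\
\Delta_\kappa=\{\delta\in H^2(X;\zz)\mid
\langle\kappa,\delta\rangle=0,\ \langle\delta,\delta\rangle=-2\}.
\end{gather*}
In the space of oriented positive 2-planes in $\kappa^\perp\subset H^2(X;\rr)$,
let $\overline M_\kappa$ be the component containing the period of $X$. Let
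$H_\delta\subset\overline M_\kappa$ consist of the planes orthogonal to
$\delta$. The space
$M_\kappa=\overline M_\kappa-\bigcup_{\delta\in\Delta_\kappa}H_\delta$
carries a universal family of marked $\kappa$-polarized K3 surfaces, whose
monodromy is a homomorphism \cite{Smi}
\[
\mu\colon\pi_1(M_\kappa)\to K(X,\omega).
\]

Seidel \cite{Sei-L} found K3 surfaces for which $K(X,\omega)$ contains a
classical pure braid group. Sheridan and Smith \cite{SS} treated two families
in which $\kappa^\perp\cap H^2(X;\zz)$ has signature $(2,1)$; there the
monodromy is split injective and $K(X,\omega)$ surjects onto a free group of
infinite rank. Smirnov \cite{Smi} proved that $K(X,\omega)$ is infinitely
generated whenever $\Delta_\kappa$ is infinite, by recovering from
$\mu(\gamma)$ the linking numbers of $\gamma$ with the divisors $H_\delta$.
Mu\~noz-Ech\'aniz \cite{ME} extended this method to arbitrary Lagrangian
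spheres in symplectic K3 surfaces. The invariants of \cite{Smi,ME} are
abelian, and so say nothing about the commutator subgroup of
$\pi_1(M_\kappa)$. In this paper we replace linking numbers by homotopy
classes.

For $\xi\in\kappa^\perp$ with $\langle\xi,\xi\rangle>0$, put
\[
\Delta_{\kappa,\xi}=\Delta_\kappa\cap\xi^\perp,\qquad
M_{\kappa,\xi}=\overline M_\kappa-
\bigcup_{\delta\in\Delta_{\kappa,\xi}}H_\delta\ \supset\ M_\kappa .
\]

\begin{theorem}\label{t:main}
Let $(X,\omega)$ be any K\"ahler K3 surface, and let $\xi\in\kappa^\perp$ be
any class of positive square.
\begin{enumerate}
\item[(a)] A loop in $M_\kappa$ with trivial monodromy is contractible in
$M_{\kappa,\xi}$. In particular, if $\xi$ is orthogonal to $\Delta_\kappa$,
then $\mu$ is injective.
\item[(b)] The group $\pi_1(M_{\kappa,\xi})$ is the pure Artin group of the
root system $\Delta_{\kappa,\xi}$, and it embeds in $K(X,\omega)$.
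\end{enumerate}
\end{theorem}

Thus $\mu$ is injective if the span of $\Delta_\kappa$ is negative definite,
or negative semidefinite with one-dimensional radical, or nondegenerate of
signature $(1,k)$. For example, if $\Omega\ne0$ is a holomorphic 2-form on any
K3 surface, this applies to $\omega=\re(e^{i\epsilon}\Omega)$ for all but
countably many $\epsilon\in\rr$. Under the hypothesis of \cite{Smi} alone we
obtain:

\begin{corollary}\label{c:free}
If $\Delta_\kappa$ is infinite, then the subgroup
$\mu(\pi_1(M_\kappa))\subset K(X,\omega)$ surjects onto a free group of
infinite rank.
\end{corollary}

By a \emph{graph} we mean a set $I$, possibly infinite, with integers
$m_{ij}=m_{ji}\geq0$ for $i\neq j$. Its Artin group $B$ has generators $t_i$,
$i\in I$, and relations
\[
t_it_j=t_jt_i\quad\text{if } m_{ij}=0,\qquad
t_it_jt_i=t_jt_it_j\quad\text{if } m_{ij}=1.
\]
Adding the relations $t_i^2=1$ gives the Coxeter group $W$, with generators
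$s_i$. The pure Artin group is $P=\ker[B\to W]$. We deduce
Theorem~\ref{t:main} from the following statement.

\begin{theorem}\label{t:twists}
Let $\{L_i\}_{i\in I}$ be one of the following collections of Lagrangian
spheres:
\begin{enumerate}
\item[(a)] the smooth rational curves on a complex K3 surface $X$, with
$\omega=\re\Omega$ and $m_{ij}=L_i\cdot L_j$;
\item[(b)] spheres in a symplectic K3 surface $(X,\omega)$, not necessarily
K\"ahler, such that $L_i$ and $L_j$ meet transversally in $m_{ij}\leq1$ points
and the graph has no cycles.
\end{enumerate}
Then the homomorphism $B\to\pi_0\symp(X,\omega)$ sending $t_i$ to the Dehn
twist along $L_i$ is injective.
\end{theorem}

Part (b) includes all ADE configurations, and so answers, for K3 surfaces, the
faithfulness question posed in \cite[\S1.1]{ME}.

The proof goes as follows. In \S\S\,\ref{s:twists}--\ref{s:heights} we show that
the Artin group of any graph acts faithfully by twists along 2-spherical
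objects. In \S\,\ref{s:floer} this is applied to the Fukaya category. There it
misses only the powers of the Garside element in the ADE case, and those are
detected by the Seiberg--Witten invariants of \cite{Smi,ME}. In
\S\,\ref{s:periods} we identify rational curves with vanishing cycles, and in
\S\,\ref{s:proof} we reach all $\kappa$ by perturbing $\kappa$ towards $\xi$.

Faithfulness of twist actions is due to Seidel and Thomas \cite{ST} in type
$A$, to Brav and Thomas \cite{BT} in types ADE, and to Ishii, Ueda and Uehara
\cite{IUU} in affine type $A$. The idea of ordering cosets of an Artin group by
harmonic heights comes from the recent work \cite{OAI} on the $K(\pi,1)$
conjecture. We use no result of that work, and claim no priority over it for
the purely algebraic Theorem~\ref{t:alg}. Shortening a complex by means of the
vanishing of its negative self-extensions follows Hara and Wemyss \cite{HW},
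and the convex function \eqref{e:h} is a variant of the support functions of
submodule polytopes in \cite{BKT}.

\begin{remark}
One would like $\mu$ to be injective for every $\kappa$. We do not prove this
when the span of $\Delta_\kappa$ contains a positive semidefinite plane, as
happens for integral $\kappa$; in that case Theorem~\ref{t:main} only bounds
the kernel. The full statement is a mirror counterpart of Bridgeland's
conjecture on stability conditions, which is proved in Picard rank one in
\cite{BB} and whose simple connectedness part is announced in general in
\cite{FLL}. Neither that conjecture nor mirror symmetry is used here.
\end{remark}

\section{Spherical twists}\label{s:twists}

In this section and the next, the graph $I$ is finite. Let $\cald$ be a
triangulated category over a field, with a dg or $A_\infty$ enhancement,
generated under shifts and cones by objects $S_i$, $i\in I$. We assume:
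\begin{enumerate}
\item[1)] Each $S_i$ is 2-spherical: $\Hom^*(S_i,S_i)\cong H^*(S^2)$, and
composition pairs $\Hom^k(S_i,E)$ perfectly with $\Hom^{2-k}(E,S_i)$ for all
$E$ and $k$.
\item[2)] For $i\ne j$, the space $\Hom^*(S_i,S_j)$ lies in degree $1$ and has
dimension $m_{ij}$.
\end{enumerate}
The twists $T_j$ are autoequivalences, with $T_jS_j\cong S_j[-1]$ and exact
triangles
\begin{equation}\label{e:tri}
\begin{gathered}
\textstyle\bigoplus_k\Hom^k(S_j,E)\otimes S_j[-k]\to E\to T_jE,\\
\textstyle T_j^{-1}E\to E\to\bigoplus_k\Hom^k(S_j,E)\otimes S_j[2-k].
\end{gathered}
\end{equation}
They satisfy the relations of $B$ \cite{ST}; we write $gE$ for the action of
$g\in B$.

The extension closure $\cala$ of the $S_i$ is the heart of a bounded
t-structure. It has finite length and its simple objects are the $S_i$; see,
e.g., \cite{KY}. We write $H^k$ for the cohomology functors, and
$\cald^{[a,b]}=\cald^{\geq a}\cap\cald^{\leq b}$. The classes $\alpha_i=[S_i]$
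form a basis of $K_0(\cald)=\zz^I$, and we compare vectors coordinatewise. The
Euler form is given by $\chi(\alpha_i,\alpha_i)=2$ and
$\chi(\alpha_i,\alpha_j)=-m_{ij}$, and $T_j$ acts on $\zz^I$ as the reflection
$s_j$. The opposite category satisfies the same assumptions, with $T_j^{-1}$
in place of $T_j$. We refer to this symmetry as \emph{duality}.

A subset $J\subset I$ is \emph{spherical} if its connected components are ADE
diagrams. For such $J$, let $\cala_J$ be the extension closure of
$\{S_j\}_{j\in J}$, and let $W_J$ and $B_J$ be the subgroups of $W$ and $B$
generated by $J$. The group $B_J$ is the Artin group of $J$ \cite{vdL}; let
$B_J^+$ be its positive monoid. A reduced word for $w\in W_J$ defines an
element $\bw\in B_J^+$, and $\bw_J$ denotes the lift of the longest element.

\begin{theorem}\label{t:alg}
Let $g\in B$ and $n\in\zz$, and suppose that $gS_i\cong S_i[-n]$ for all $i$.
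Then either $g=1$, or $I$ is spherical and $g=\bw_I^{\,n}$.
\end{theorem}

The proof is in \S\,\ref{s:heights}. Here we work out how twists change the
lowest cohomology of an object.

\begin{lemma}\label{l:one}
Let $j\in I$ and $E\in\cald$.
\begin{enumerate}
\item[(a)] For $i\ne j$ and all $k$, the object $S_i$ has the same
multiplicity in $H^k(E)$ and in $H^k(T_jE)$.
\item[(b)] Let $E\in\cald^{\geq a}$. Then $T_jE\in\cald^{\geq a}$. Moreover,
$T_j^{-1}E\in\cald^{\geq a}$ iff $\Hom(S_j,H^aE)=0$.
\item[(c)] Let $E\in\cald^{\leq b}$. Then $T_j^{-1}E\in\cald^{\leq b}$.
Moreover, $T_jE\in\cald^{\leq b}$ iff $\Hom(H^bE,S_j)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the cohomology sequence of \eqref{e:tri}. In (b) we have
$\Hom^k(S_j,E)=0$ for $k<a$, and $\Hom^a(S_j,E)=\Hom(S_j,H^aE)$. As $S_j$ is
simple, the map $\Hom(S_j,H^aE)\otimes S_j\to H^aE$ is injective, so
$T_jE\in\cald^{\geq a}$. If $\Hom^a(S_j,E)=0$, the second triangle gives
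$T_j^{-1}E\in\cald^{\geq a}$. The converse follows from
$\Hom^a(S_j,E)=\Hom^{a-1}(S_j,T_j^{-1}E)$. Part (c) is dual to (b).
\end{proof}

For the rest of this section $J$ is spherical. Call $E$ \emph{$(J,a)$-free} if
$E\in\cald^{\geq a}$ and $\Hom(S_j,H^aE)=0$ for all $j\in J$.

\begin{lemma}\label{l:reduced}
Let $w\in W_J$ and $j\in J$.
\begin{enumerate}
\item[(a)] If $\ell(ws_j)>\ell(w)$, then $\bw S_j\in\cala_J$. If
$\ell(s_jw)>\ell(w)$, then $\bw^{-1}S_j\in\cala_J$.
\item[(b)] If $E$ is $(J,a)$-free, then $\bw^{-1}E\in\cald^{\geq a}$.
Conversely, if $\bw_J^{-1}E\in\cald^{\geq a}$, then $E$ is $(J,a)$-free.
\item[(c)] $\bw^{-1}\cald^{\geq k}\subset\cald^{\geq k-1}$ and
$\bw\cald^{\leq k}\subset\cald^{\leq k+1}$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By duality it is enough to prove the first claim, and we use induction on
$\ell(w)$. If $w\neq1$, pick $i$ with $\ell(ws_i)<\ell(w)$, and write $w=w'u$
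with $w'$ the shortest element of $wW_{\{i,j\}}$. Then either $u=s_i$, or
$m_{ij}=1$ and $u=s_js_i$. If $m_{ij}=0$, then $T_iS_j=S_j$. If $m_{ij}=1$,
then $T_iS_j$ and $T_j^{-1}S_i$ are both the non-split extension of $S_i$ by
$S_j$, so that $T_jT_iS_j\cong S_i$. In all cases $\bw S_j$ lies in the
extension closure of $\bw'S_i$ and $\bw'S_j$, which are in $\cala_J$ by
induction.

(b) Suppose that $\bw^{-1}E\in\cald^{\geq a}$ and $\ell(ws_j)>\ell(w)$. By (a),
\[
\Hom^a(S_j,\bw^{-1}E)=\Hom(\bw S_j,H^aE)=0,
\]
so $T_j^{-1}\bw^{-1}E\in\cald^{\geq a}$. The first claim follows by induction.
For the converse, note that $1$ and all $t_j^{-1}$, $j\in J$, lie in
$B_J^+\bw_J^{-1}$, and apply Lemma~\ref{l:one}(b).

(c) Every object of $\cald^{\geq k}$ is $(J,k-1)$-free. The second inclusion
is dual.
\end{proof}

\begin{lemma}\label{l:formula}
Let $E$ be $(J,a)$-free, and let $w\in W_J$.
\begin{enumerate}
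\item[(a)] For every subobject $N\subset H^{a+1}E$ lying in $\cala_J$,
\[
[H^a(\bw^{-1}E)]\geq w^{-1}\big([H^aE]-[N]\big),
\]
and equality holds for some such $N$.
\item[(b)] If $j\in J$ and $\ell(s_jw)>\ell(w)$, then
$[H^a(\bw^{-1}T_jE)]\geq[H^a(\bw^{-1}E)]$.
\end{enumerate}
In both inequalities the two sides have the same coordinates outside $J$.
\end{lemma}

\begin{proof}
The last sentence follows from Lemma~\ref{l:one}(a).

(a) Write $H=H^{a+1}E$. Let $E_N$ be the fiber of
$\tau_{\leq a+1}E\to(H/N)[-a-1]$, and let $E'$ be the cone of $E_N\to E$. The
cohomology of $E_N$ is $H^aE$ in degree $a$ and $N$ in degree $a+1$. Also
$E'\in\cald^{\geq a+1}$ and $H^{a+1}E'=H/N$. By Lemmas \ref{l:one}
and~\ref{l:reduced}, $\bw^{-1}E_N\in\cald^{[a,a+1]}$ and
$\bw^{-1}E'\in\cald^{\geq a}$. Hence
\begin{equation}\label{e:two}
[H^a(\bw^{-1}E)]\geq[H^a(\bw^{-1}E_N)]\geq w^{-1}\big([H^aE]-[N]\big).
\end{equation}
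Since $\bw^{-1}H\in\cald^{[-1,0]}$, there is a triangle
$F[1]\to\bw^{-1}H\to F'$ with $F\in\cala_J$ and $F'\in\cala$. Applying $\bw$
gives a triangle $N\to H\to Q$ with $N\in\cald^{[-1,0]}$ and
$Q\in\cald^{[0,1]}$. Its cohomology sequence shows that it is a short exact
sequence in $\cala$, with $N\in\cala_J$. For this $N$ we have
$\bw^{-1}E_N\in\cald^{\leq a}$ and $\bw^{-1}E'\in\cald^{\geq a+1}$, so both
inequalities in \eqref{e:two} are equalities.

(b) The fiber of $E\to T_jE$ is a sum of objects $S_j[-k]$ with $k>a$. By
Lemma~\ref{l:reduced}(a), its image under $\bw^{-1}$ lies in
$\cald^{\geq a+1}$. So $H^a(\bw^{-1}E)\to H^a(\bw^{-1}T_jE)$ is injective.
\end{proof}

Order each coset $B_Jg$ by setting $f\leq f'$ if $f'\in B_J^+f$. We recall
from \cite{BS} that intervals are finite, that any two elements have a common
upper bound and a common lower bound, and that $f\mapsto\bw_Jf$ is an
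automorphism of the order. Moreover, an element of $B_J^+$ that is left
divisible by $t_i$ and by $t_j$ is left divisible by $\bw_{\{i,j\}}$.

\begin{lemma}\label{l:meet}
For any $E\in\cald$, each of the sets
\[
U=\{f\in B_Jg\mid fE\in\cald^{\geq a}\},\qquad
U'=\{f\in B_Jg\mid fE\text{ is $(J,a)$-free}\}
\]
is closed upwards and contains a common lower bound of any two of its
elements.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:reduced}(b) we have $U'=\bw_JU$, so it suffices to treat $U$.
This set is closed upwards by Lemma~\ref{l:one}(b). Given two of its elements,
choose an interval $[f_-,f_+]$ containing both. Every element of the finite
set $U_0=U\cap[f_-,f_+]$ is reached from $f_+$ by moves $f\to t_j^{-1}f$
inside $U_0$. Suppose that $f$, $t_i^{-1}f$ and $t_j^{-1}f$ lie in $U_0$. Then
$fE$ is $(\{i,j\},a)$-free, so $\bw_{\{i,j\}}^{-1}f\in U$. This element is
$\geq f_-$ by the divisibility property above. So the moves are locally
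confluent, and by Newman's diamond lemma $U_0$ has a least element.
\end{proof}

\section{Heights of spherical cosets}\label{s:heights}

Fix integers $n_i>0$, put $G=\bigoplus_iS_i^{\oplus n_i}$, and fix integers
$a\leq b$. In this section a \emph{coset} is a pair $(J,B_Jg)$ with $J$
spherical; we write it as $B_Jg$ and order cosets by inclusion of both entries.
An element $g$ is \emph{admissible} (for $[a,b]$) if $gG\in\cald^{[a,b]}$. A
coset is admissible if it contains an admissible element. A \emph{path} is a
finite sequence of admissible cosets in which consecutive terms are comparable.
Until the proof of Theorem~\ref{t:alg} we assume that $a<b$, and we consider
admissible cosets and representatives only.

Let $\pi_J\colon\rr^I\to\rr^J$ be the $\chi$-orthogonal projection. The inverse
of an ADE Cartan matrix has positive entries, so
$\alpha_i-\pi_J\alpha_i\geq\alpha_i$ for $i\notin J$. Put $v(g)=[H^a(gG)]$, and
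for $c=B_Jg$ put
\[
\bar v(c)=v(g)-\pi_Jv(g)=\sum_{i\notin J}v_i(g)\,(\alpha_i-\pi_J\alpha_i)\geq0,
\qquad e_i(c)=\chi(\alpha_i,\bar v(c)).
\]
By Lemma~\ref{l:one}(a), these do not depend on $g\in c$. Note that $e_i(c)=0$
for $i\in J$. Fix a linear function $\eta$ on $\rr^I$ whose coefficients are
positive and linearly independent over $\qq$. The \emph{height} of $c$ is
$\eta(c)=\eta(\bar v(c))$. The vectors $\bar v(c)$ are rational with bounded
denominators. Hence only finitely many heights lie below any given number, and
$\eta(c)$ determines $\bar v(c)$.

Let $c'=B_{J'}g\subset c=B_Jg$, and put $u=\pi_Jv(g)=v(g)-\bar v(c)$. Then
\[
\bar v(c')-\bar v(c)=u-\pi_{J'}u=\pi_J\bar v(c').
\]
Applying $\eta$, we get
\begin{equation}\label{e:diff}
\eta(c')-\eta(c)=\sum_{i\in J-J'}\beta_i\,u_i
=\sum_{i\in J-J'}\beta'_i\,e_i(c'),
\end{equation}
where the numbers $\beta_i,\beta_i'$ are positive and depend only on $J'$ and
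$J$.

We first study the subcosets of a fixed coset $c$ of type $J$. Call $g\in c$
\emph{free} if it is admissible and $gG$ is $(J,a)$-free. In that case all the
elements $\bw^{-1}g$, $w\in W_J$, are admissible. Write
$\theta\in(\rr^J)^*$ as $\theta=w\lambda=\lambda\circ w^{-1}$, where $w\in W_J$
and $\lambda(\alpha_i)\geq0$ for all $i\in J$. With
$J'=\{i\in J\mid\lambda(\alpha_i)=0\}$, define
\[
c_g(\theta)=B_{J'}\bw^{-1}g,\qquad
h_g(\theta)=\lambda\big(\pi_Jv(\bw^{-1}g)\big).
\]
The coset $c_g(\theta)$ depends only on the open face of the Weyl fan that
contains $\theta$, and incident faces give comparable cosets. By
\eqref{e:diff}, on a ray of the fan $h_g(\theta)$ has the sign of
$\eta(c_g(\theta))-\eta(c)$. By Lemma~\ref{l:formula}(a),
\begin{equation}\label{e:h}
h_g(\theta)=\max\big\{\theta\big(\pi_Jv(g)-[N]\big)\ \big|\
N\subset H^{a+1}(gG),\ N\in\cala_J\big\}.
\end{equation}
So $h_g$ is convex, and it is linear on each closed face.

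\begin{lemma}\label{l:free}
\begin{enumerate}
\item[(a)] Every subcoset of $c$ equals $c_g(\theta)$ for some free $g$ and
some $\theta$.
\item[(b)] From any two free elements one can reach a common free element by
steps $t_jg\to g$, $j\in J$, through free elements.
\item[(c)] If $g$ and $g^+=t_jg$ are free and $\theta(\alpha_j)\geq0$, then
\[
c_g(\theta)=c_{g^+}(s_j\theta),\qquad
h_g(\theta)=h_{g^+}(s_j\theta)\leq h_{g^+}(\theta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $f\in c$ be admissible. Choose $w\in W_J$ of maximal length such that
$g=\bw f$ is admissible. It suffices to show that $g$ is free. Put $E=gG$, and
suppose that $S_j\subset H^aE$ for some $j\in J$. Then $t_j^{-1}g$ does not
send $G$ into $\cald^{\geq a}$, so $t_j^{-1}g\not\geq f$, and hence
$\ell(s_jw)>\ell(w)$. Since $a<b$,
\[
\Hom(H^bE,S_j)\subset\Hom(H^bE,H^aE)=\Hom^{a-b}(E,E)=\Hom^{a-b}(G,G)=0.
\]
So $t_jg$ is admissible by Lemma~\ref{l:one}, contrary to the choice of $w$.

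(b) Apply Lemma~\ref{l:meet} to $U'$. The condition $gG\in\cald^{\leq b}$
passes to smaller elements by Lemma~\ref{l:one}(c).

(c) We can write $\theta=w\lambda$ with $\ell(s_jw)>\ell(w)$. The lift of
$s_jw$ is $t_j\bw$, and $(t_j\bw)^{-1}g^+=\bw^{-1}g$. This gives the two
equalities. The inequality is Lemma~\ref{l:formula}(b).
\end{proof}

\begin{lemma}\label{l:down}
Any two subcosets of $c$ of height less than $\eta(c)$ are joined by a path of
such subcosets.
\end{lemma}

\begin{proof}
By \eqref{e:diff} and Lemma~\ref{l:free}(a), each of the two is contained in
the coset of a ray on which some $h_g$ is negative. Call such a ray
\emph{negative}.

For fixed $g$, the cosets of any two negative rays are joined. Indeed, $h_g<0$
on a segment between the rays, by convexity. So every face met by the segment
has a negative ray. Two negative rays of one face span a 2-dimensional face,
whose coset has height less than $\eta(c)$ by \eqref{e:diff}.

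If $g$ and $g^+=t_jg$ are free and $h_{g^+}$ has a negative ray, then by
Lemma~\ref{l:free}(c) it has one in the half-space $\theta(\alpha_j)\leq0$. The
coset of that ray is also the coset of a negative ray of $h_g$. Now apply
Lemma~\ref{l:free}(b).
\end{proof}

Call a coset \emph{minimal} if none of its subcosets has smaller height.

\begin{lemma}\label{l:tie}
If $c'\subset c$ have the same height and $c'$ is minimal, then $c$ is minimal.
\end{lemma}

\begin{proof}
We use induction on $|J|$, and assume $c'\ne c$. The converse of the lemma is
trivial. So, by induction, two comparable proper subcosets of $c$ of height
$\eta(c)$ are either both minimal or both not.

Call a free $g\in c$ \emph{good} if $c_g(\theta)$ is minimal and has height
$\eta(c)$ for some $\theta\ne0$. For such $g$ and $\theta$ we have
$\bar v(c_g(\theta))=\bar v(c)$. In a chamber containing $\theta$, the vector
$u=v(\bw^{-1}g)-\bar v(c)$ therefore vanishes outside $J'$. It is nonnegative
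on $J'$, by minimality and \eqref{e:diff}. So $h_g(\theta)=0$ is a local
minimum, and $h_g\geq0$ by convexity. The zero set $O_g$ of $h_g$ is then a
convex cone. It is a union of faces whose cosets have height $\eta(c)$, and
minimality of these cosets is constant on each component of $O_g-\{0\}$.

We claim that if $g$ is free and $g^+=t_jg$ is good, then $g$ is good. Choose
$\theta$ for $g^+$ as above. By Lemma~\ref{l:free}(c), we are done if
$\theta(\alpha_j)\leq0$. Otherwise $s_j\theta\in O_{g^+}$, and we must show that
$c_g(\theta)=c_{g^+}(s_j\theta)$ is minimal. This is clear if $O_{g^+}-\{0\}$
is connected.

In the remaining case $O_{g^+}$ is a line and $s_j\theta=-\theta$, so $\theta$
is a positive multiple of $\chi(\alpha_j,\cdot)$. As $h_{g^+}(\pm\theta)=0$,
every $N$ in formula \eqref{e:h} for $g^+$ satisfies $\chi(\alpha_j,[N])=0$.
Applying this to a composition series, we see that all simple factors $S_i$ of
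$N$ satisfy $\chi(\alpha_j,\alpha_i)=0$. Hence $h_{g^+}$ is linear on the
annihilator of $\{\alpha_i\mid i\in J,\ \chi(\alpha_j,\alpha_i)=0\}$. Being
nonnegative, it vanishes there. So this annihilator is a line, which means that
$j$ has no neighbours in $J$. Thus $t_j$ commutes with $B_{J-\{j\}}$, and
\[
c_g(\theta)=B_{J-\{j\}}\,g,\qquad c_{g^+}(\theta)=B_{J-\{j\}}\,g^+.
\]
If the first coset were not minimal, there would be an admissible element $pg$,
$p\in B_{J-\{j\}}$, with $v_i(pg)<\bar v_i(c)$ for some $i\in J-\{j\}$. By
Lemma~\ref{l:one}(a), in every degree the cohomology of $pg^+G=t_jpgG$ contains
$S_j$ as often as that of $g^+G$, and each other simple object as often as that
of $pgG$. So $pg^+$ is admissible and $v_i(pg^+)<\bar v_i(c)$. This contradicts
the minimality of the second coset, and the claim follows.

By Lemma~\ref{l:free}(a), a good element exists. If $c$ were not minimal, some
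$h_g$ would have a negative ray. Both properties persist along the steps of
Lemma~\ref{l:free}(b), the second by the proof of Lemma~\ref{l:down}. We would
get a good element $g_0$ such that $h_{g_0}$ has a negative ray, which is
impossible.
\end{proof}

Let $L(c)$ be the set of cosets that are comparable with $c$ and have smaller
height.

\begin{lemma}\label{l:peak}
Let $c_1,\dots,c_k$ be a path all of whose terms have height $r$. Then the sets
$L(c_1),\dots,L(c_k)$ are all empty or all non-empty, and any two elements of
their union are joined by a path of cosets of height less than $r$.
\end{lemma}

\begin{proof}
Let $c=B_Jg$, and put $R(c)=\{i\mid e_i(c)>0\}$. We first show that
$J\cup R(c)$ is spherical. Let $J''$ be a component of this set that meets
$R(c)$. Let $A$ be its Cartan matrix, and let $z$ be the restriction of
$\bar v(c)$ to $J''$. Then $z\geq0$ and $(Az)_i\geq e_i(c)\geq0$, with
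$Az\ne0$. By Vinberg's trichotomy \cite[Theorem 4.3]{Kac}, an indecomposable
generalized Cartan matrix with such a vector is of finite type, as required.

By \eqref{e:diff}, $B_{J\cup R}\,g\in L(c)$ for every non-empty $R\subset R(c)$.
By \eqref{e:diff} again, every element of $L(c)$ containing $c$ contains one of
these cosets. So any two elements of $L(c)$ that contain $c$ are joined through
$B_{J\cup R(c)}\,g$. Two elements contained in $c$ are joined by
Lemma~\ref{l:down}. Two elements of different kinds are comparable. This
settles the case $k=1$.

It remains to treat two cosets $c'=B_{J'}g\subset c=B_Jg$ of equal height. Then
$R(c')=R(c)$. If this set contains some $i$, the cosets
$B_{J'\cup\{i\}}\,g\in L(c')$ and $B_{J\cup\{i\}}\,g\in L(c)$ are comparable. If
it is empty, both $L(c')$ and $L(c)$ consist of subcosets. Then
$L(c')\subset L(c)$, and by Lemma~\ref{l:tie} the first set is empty only if
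the second is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:alg}]
By Lemma~\ref{l:peak}, if the maximal height on a path exceeds the heights of
both ends, we can lower it without moving the ends. After finitely many such
steps the maximum is attained at an end.

Suppose that both ends have height zero. Then we get a path of height zero. If
$g$ is a free element of a coset of type $J$ and height zero, then $H^a(gG)$
lies in $\cala_J$ and has no simple subobject, so it vanishes. Hence the new
path is admissible for $[a+1,b]$.

\emph{Step 1: if $gG\in\cala$, then $g=1$.} A word for $g$ gives a path from
$\{1\}$ to $\{g\}$, admissible for some interval $[a,b]$ containing $0$. By the
above we can raise $a$ to $0$, and by duality we can then lower $b$ to $0$. It
now suffices to show that, for $J$ spherical, $f=1$ is the only element of
$B_J$ with $fG\in\cala$; for then, inductively, every term of the path contains
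$1$. By Lemma~\ref{l:meet}, the elements $1$ and $f$ have a common lower bound
$f_0$ with $f_0G\in\cald^{\geq0}$. Since $t_j^{-1}G\notin\cald^{\geq0}$ for all
$j$, we have $f_0=1$, so $f\in B_J^+$. Since $t_jG\notin\cald^{\leq0}$ for all
$j$, Lemma~\ref{l:one}(c) gives $f=1$.

\emph{Step 2: $I$ is spherical.} Lemma~\ref{l:reduced}(a) gives
$\bw_IS_i\in\cala[-1]$, and $\bw_IS_i$ has the class of a negative simple root.
So $\bw_I[1]$ permutes the $S_i$, and Step 1 applies to $\bw_I^{-n}g$.

\emph{Step 3: $I$ is not spherical.} By Step 1 it suffices to show that $n=0$.
The group $B$ is the product of the Artin groups of the components of $I$, so
we may assume that $I$ is connected. Suppose that $n\neq0$. Inverting $g$, we
may assume $n>0$. By \cite[Theorem 4.3]{Kac} we can choose the $n_i$ so that
$\chi(\alpha_i,[G])\leq0$ for all $i$. As before, there is a path from $\{1\}$
to $\{g\}$ admissible for some $[0,b]$ with $b\geq n$. For this interval,
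$\{g\}$ has height zero, $\{1\}$ has height $r>0$, and $L(\{1\})$ is empty by
\eqref{e:diff}. We may assume that all heights on the path are at most $r$. Then
Lemma~\ref{l:peak} shows that the path never leaves height $r$, a
contradiction.
\end{proof}

\section{Dehn twists and the Fukaya category}\label{s:floer}

Let $(X,\omega)$ be a symplectic K3 surface; recall that $c_1(X,\omega)=0$.
Graded Lagrangian spheres \cite{Sei-G} in $X$ are objects of the Fukaya
category, a $\zz$-graded $A_\infty$-category over the Novikov field. In this
dimension its construction needs only classical transversality; see
\cite[\S\S\,8--9]{Sei-Q} and \cite{SS}. We use three standard properties.
\begin{enumerate}
\item[1)] Morphisms are given by Floer cohomology, and every graded Lagrangian
sphere is a 2-spherical object.
\item[2)] Spheres that are isotopic as graded Lagrangians are isomorphic.
\item[3)] If the Dehn twist $\tau_L$ is graded trivially away from $L$, then
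$\tau_L(L')\cong T_L(L')$ for every graded Lagrangian sphere $L'$. This is
Seidel's exact triangle \cite{Sei-E}; see \cite{Sei-Q,Oh} for closed
Calabi--Yau manifolds.
\end{enumerate}
Dehn twists along disjoint spheres commute, twists along spheres meeting
transversally once satisfy the braid relation, and $\tau_L^2\in K(X,\omega)$;
see \cite{Sei-L}. Our only input from gauge theory is the following.

\begin{theorem}[Mu\~noz-Ech\'aniz, {\cite[Theorem 1]{ME}}]\label{t:ME}
For an ADE configuration of Lagrangian spheres in a symplectic K3 surface, the
homomorphism $P\to K(X,\omega)$ induces an injection on abelianizations.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:twists}]
A word involves finitely many generators, so we may assume that $I$ is finite.
We first grade the spheres so that $HF^*(L_i,L_j)$, $i\ne j$, lies in degree
$1$ and has dimension $m_{ij}$. In case (b) this is done one sphere at a time,
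since the graph has no cycles.

In case (a), choose a hyperk\"ahler metric, and rotate the complex structure so
that $\omega$ becomes K\"ahler. All complex tangent lines of the original
structure become special Lagrangian planes of one phase. Give all the $L_i$ the
same constant grading. At a transverse intersection point the degree is
$(\phi_1+\phi_2)/\pi$, where $\phi_1,\phi_2\in(0,\pi)$ are the characteristic
angles of the two planes. Being an integer, it equals $1$. At a tangency, move
$L_j$ by a small generic translation in holomorphic Darboux coordinates,
cutting off the Hamiltonian away from the point. The new intersection points
are transverse, and both spheres are holomorphic near them. So the Floer
complex has $L_i\cdot L_j$ generators, all of degree $1$.

Now let $g\in B$ map to the identity. The corresponding product of graded Dehn
twists is isotopic to a graded lift of the identity, that is, to a shift
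$[-n]$. By 2) and 3), the hypothesis of Theorem~\ref{t:alg} holds for
$S_i=L_i$. So either $g=1$, or $I$ is spherical and $g=\bw_I^n$.

In the latter case $g^2\in P$, and we must show that $n=0$. If $I$ is connected,
this follows from Theorem~\ref{t:ME}, because $\bw_I^2$ has nonzero exponent
sum. In general we use its companion \cite[Theorem 2]{ME}: squared Dehn twists
along Lagrangian spheres whose classes are pairwise distinct up to sign are
linearly independent in the abelianization of $K(X,\omega)$. The abelianization
of $P$ is free on the meridians of the root hyperplanes \cite{Br}. These map to
squared twists along spheres representing the distinct positive roots, so
$P\to K(X,\omega)$ is again injective on abelianizations, and $n=0$.
\end{proof}

\section{Period domains and vanishing cycles}\label{s:periods}

We refer to \cite{BHPV,Huy} for the Torelli theorem and the K\"ahler cone. Fix
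$\kappa$ and $\xi$ as in Theorem~\ref{t:main}, scaled to have square $1$. The
space $V=\{\kappa,\xi\}^\perp$ has signature $(1,19)$. A plane in
$\overline M_\kappa$ meets $V$ in a line. It therefore has a unique oriented
basis $(\xi+x,\,y)$ with
\[
x,y\in V,\qquad\langle y,y\rangle=1,\qquad\langle x,y\rangle=0,\qquad
\langle x,x\rangle>-1 .
\]
Here $y$ ranges over one sheet $\hh$ of the hyperboloid. So
$\overline M_\kappa$ is the open unit disc bundle of the hyperbolic space $\hh$.
For $\delta\in\Delta_{\kappa,\xi}$, the divisor $H_\delta$ is given by
$\langle x+iy,\delta\rangle=0$.

Let $W$ be generated by the reflections in $\Delta_{\kappa,\xi}$. It is a
discrete reflection group of $\hh$. It acts freely on $M_{\kappa,\xi}$, because
the stabilizer of a point $(x,y)$ is generated by reflections. Choose $y_0$ in
an open chamber, and take $(0,y_0)\in M_\kappa$ as the basepoint. By Yau's
theorem, the fiber over it has a hyperk\"ahler triple
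$(\omega_\kappa,\omega_\xi,\omega_{y_0})$ in the classes $(\kappa,\xi,y_0)$. By
Moser's theorem, we may identify $(X,\omega)$ with this fiber endowed with
$\omega_\kappa$.

Let $Y$ be the same manifold, with the complex structure for which
$\Omega=\omega_\kappa+i\omega_\xi$ is holomorphic. The $(-2)$-classes in
$\operatorname{Pic}Y$ form the set $\Delta_{\kappa,\xi}$, and each of them is
effective up to sign. The chamber of $y_0$ consists of the K\"ahler classes of
$Y$ of square $1$. It is cut out by the classes $\delta_i$ of the smooth
rational curves $C_i\subset Y$, $i\in I$. Thus $W$ is the Coxeter group of the
graph $m_{ij}=C_i\cdot C_j$. Let $B$ and $P$ be its Artin group and pure Artin
group; the latter is the group meant in Theorem~\ref{t:main}(b).

Let $y_i\in\hh$ be the foot of the perpendicular from $y_0$ to the wall
$\delta_i^\perp$. It is proportional to $y_0+c\,\delta_i$ with $c>0$, so it is
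positive on every irreducible curve in $Y$ other than $C_i$. Hence it lies on no
other wall. Let $\gamma_i$ be the path that runs from $(0,y_0)$ towards
$(0,y_i)$, makes a small positive half-turn around $H_{\delta_i}$, and continues
to $(0,s_iy_0)$. It defines a loop in $M_{\kappa,\xi}/W$.

\begin{lemma}\label{l:gen}
The assignment $t_i\mapsto\gamma_i$ defines a surjection
$B\to\pi_1(M_{\kappa,\xi}/W)$.
\end{lemma}

\begin{proof}
The argument is that of \cite{Br,vdL}. A generic loop avoids the locus where $y$
lies on two or more walls. The rest of $M_{\kappa,\xi}/W$ consists of a
contractible open set lying over the chamber and of one contractible
hypersurface over each open facet. So the fundamental group is generated by the
loops that cross one of these hypersurfaces once, namely the $\gamma_i^{\pm1}$.

Let $m_{ij}\leq1$. The projection of $y_0$ to $\{\delta_i,\delta_j\}^\perp$ is
$y_0+c\,\delta_i+c'\delta_j$ with $c,c'>0$. As before, the only roots orthogonal
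to it are those spanned by $\delta_i$ and $\delta_j$. Near the corresponding
point, $M_{\kappa,\xi}$ is the product of a ball with the local complement of
the complexified arrangement of type $A_1\times A_1$ or $A_2$. The loops
$\gamma_i$ and $\gamma_j$ can be moved into this neighbourhood, where they
satisfy the required relation by \cite{Br}.
\end{proof}

Now suppose that $\Delta_{\kappa,\xi}=\Delta_\kappa$, so that
$M_{\kappa,\xi}=M_\kappa$. The group $W$ acts on the universal family by
changing the marking, and it fixes $\kappa$. So the monodromy extends to
$\pi_1(M_\kappa/W)\to\pi_0\symp(X,\omega)$. The closed forms in the class
$\kappa$ that tame a given complex structure form a convex set. Hence any family
of such forms can be used to compute the monodromy.

\begin{lemma}\label{l:PL}
The monodromy along $\gamma_i$ is the Dehn twist along $C_i$.
\end{lemma}

\begin{proof}
Write $C=C_i$ and $\delta=\delta_i$. For $y$ in the chamber, the fiber over
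$(0,y)$ is the hyperk\"ahler rotation of $Y$ with its Ricci-flat K\"ahler form
$\omega_y$. It has holomorphic form $\omega_\xi+i\omega_y$ and K\"ahler form
$\omega_\kappa$. As $\omega_\kappa$ does not depend on $y$, we may replace $y_0$
with a point $y$ close to $y_i$.

\emph{Step 1: the monodromy is a Dehn twist.} Take an $s_i$-invariant
holomorphic disc transverse to $H_\delta$ at $(0,y_i)$, and let $D$ be its
quotient by $s_i$. The family over the punctured disc extends to a proper map
$p\colon\calz\to D$, where $\calz$ is smooth and the central fiber $Z_0$ is a K3
surface with one node \cite{At,BW}. The holomorphic 2-forms on the fibers are
multiples of the residues of a holomorphic volume form on $\calz$. By Vey's
Morse lemma \cite{Vey}, there are coordinates near the node in which this volume
form is $dz_1\wedge dz_2\wedge dz_3$ and $p$ is a function of
$q=z_1^2+z_2^2+z_3^2$.

The class $\kappa$ contains an orbifold K\"ahler form on $Z_0$ \cite{KT}. Near
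the node, which is $\cc^2/\pm1$, this form has a potential comparable to $|z|$.
Replace the potential by its regularized maximum with $|z|^2+c$, for small
$c>0$. The new K\"ahler form is the restriction of the standard form of $\cc^3$
near the node. After shrinking $D$, extend it to a closed 2-form $\omega'$ on
$\calz$ that is standard near the node: away from the node, pull it back by a
retraction onto $Z_0$, and interpolate primitives on the overlap. On fibers near
$Z_0$, the form $\omega'$ is taming and has class $\kappa$.

By the symplectic Picard--Lefschetz theorem \cite{Sei-E}, the monodromy is the
Dehn twist along the $\omega'$-Lagrangian sphere $\Sigma=\sqrt q\,S^2$, whose
class is $\pm\delta$. The residue form has constant phase on $\Sigma$. Since
$\langle\xi,\delta\rangle=0$, it follows that $\omega_\xi$ vanishes on $\Sigma$
in the fiber over $(0,y)$.

\emph{Step 2: $\Sigma$ deforms to $C$.} On that fiber put
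$\omega_r=(1-r)\omega'+r\omega_\kappa$, for $0\leq r\leq1$. By Moser's theorem,
it suffices to join $\Sigma$ to $C$ by a smooth family of $\omega_r$-Lagrangian
spheres.

Since $\omega_r$ is taming, the forms $\omega_r,\omega_\xi,\omega_y$ span a
positive 3-plane in $\Lambda^2$ at every point. So there is a unique
almost-complex structure $\calj_r$ that is tamed by $\omega_y$ and whose complex
lines are the planes on which $\omega_r$ and $\omega_\xi$ both vanish. The
sphere $\Sigma$ is $\calj_0$-holomorphic, and $\calj_1$ is the complex structure
of $Y$. By positivity of intersections, each $\calj_r$ has at most one embedded
holomorphic sphere in the class $\delta$. We show that the set of $r$ for which
there is one is closed and open.

A Gromov limit of such spheres gives a decomposition $\delta=\sum k_lA_l$, with
$k_l>0$, into classes of simple $\calj_r$-holomorphic spheres. Each $A_l$ is
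orthogonal to $\kappa$ and $\xi$, so $A_l\in\operatorname{Pic}Y$. Also
$\langle A_l,y\rangle>0$, and $A_l^2\geq-2$ by adjunction. By Riemann--Roch,
$A_l$ is effective on $Y$. But the irreducible curve $C$ is the only effective
divisor in the class $\delta$. So the limit is a single simple sphere, and it is
embedded by adjunction. This proves closedness.

For openness we argue as in \cite{McL}. Let $L$ be the sphere for the parameter
$r$. We seek nearby spheres on which $\omega_{r'}$ and $\omega_\xi$ vanish. Both
restrictions are exact, since $\delta$ is orthogonal to $\kappa$ and $\xi$.
Identify a normal field $\nu$ with the 1-form $\sigma=\iota_\nu\omega_r|_L$.
Then $\iota_\nu\omega_\xi|_L=f_1\sigma+f_2{*\sigma}$, with $f_2$ nowhere zero.
The linearized equation is given by the operator
\[
\sigma\mapsto\big(d\sigma,\ d(f_1\sigma+f_2{*\sigma})\big)
\]
from 1-forms on $L$ to pairs of exact 2-forms. It is homotopic through elliptic
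operators to $(d,\pm d*)$, so it has index zero. An element of its kernel has
the form $\sigma=d\psi$ with $\int_Lf_2\,d\psi\wedge*d\psi=0$, and therefore
vanishes. By the implicit function theorem, the sphere persists and depends
smoothly on $r$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Suppose first that $\Delta_{\kappa,\xi}=\Delta_\kappa$. By Lemma~\ref{l:PL}, the
composition
\[
B\to\pi_1(M_\kappa/W)\to\pi_0\symp(X,\omega)
\]
is the homomorphism of Theorem~\ref{t:twists}(a) for $Y$, so it is injective.
The first arrow is onto by Lemma~\ref{l:gen}. Hence it is an isomorphism, and
the second arrow is injective. Passing to the kernels of the maps to $W$, we
find that $\pi_1(M_\kappa)\cong P$ and that $\mu$ is injective.

In general, let $\rho_\epsilon$ be the isometry of $H^2(X;\rr)$ that rotates the
plane spanned by $\kappa$ and $\xi$ through the angle $\epsilon$ and is the
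identity on $V$. Put $\kappa_\epsilon=\rho_\epsilon\kappa$. For all but
countably many $\epsilon$ we have
$\Delta_{\kappa_\epsilon}=\Delta_{\kappa,\xi}$; call such $\epsilon$ generic.
For generic $\epsilon$, the map $\rho_\epsilon$ is a homeomorphism
$M_{\kappa,\xi}\to M_{\kappa_\epsilon}$, and the previous paragraph applies to
the pair $(\kappa_\epsilon,\rho_\epsilon\xi)$. So $\pi_1(M_{\kappa,\xi})\cong P$.
By Theorem~\ref{t:twists}(a) for $Y$, the group $P$ embeds in
$\pi_0\symp(X,\omega)$. Its image lies in $K(X,\omega)$, since $P$ is the normal
closure of the elements $t_i^2$ in $B$. This proves (b).

To prove (a), let $\gamma\colon S^1\to M_\kappa$ be a smooth loop with trivial
monodromy. The marked K3 surfaces endowed with a K\"ahler class form a fine
moduli space. It is the open set of those pairs, consisting of a positive plane
and a positive class orthogonal to it, which have no common orthogonal root; see
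\cite[Ch.\,VIII]{BHPV} and \cite[\S\,3.2]{SS}. For small $\epsilon$, the pairs
$(\rho_\epsilon\gamma(s),\kappa_\epsilon)$ lie in this set. We obtain a smooth
family of K3 surfaces over $S^1\times(-\epsilon_0,\epsilon_0)$, with K\"ahler
forms $\omega_{s,\epsilon}$ in the classes $\kappa_\epsilon$.

As $\mu(\gamma)=1$, this family has a smooth trivialization over
$S^1\times\{0\}$ in which $\omega_{s,0}=\omega$ for all $s$. Extend the
trivialization to all $\epsilon$. For fixed small $\epsilon$, the forms
$\omega_{s,\epsilon}$ are cohomologous to each other and uniformly close to
$\omega$. So the loop they form contracts linearly through cohomologous
symplectic forms, and $\rho_\epsilon\gamma$ has trivial monodromy. Take
$\epsilon$ small and generic. By the first paragraph, $\rho_\epsilon\gamma$ is
contractible in $M_{\kappa_\epsilon}$. Hence $\gamma$ is contractible in
$M_{\kappa,\xi}$. \qed

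\begin{proof}[Proof of Corollary \ref{c:free}]
Since $\Delta_\kappa$ is infinite, it contains roots $\delta$ and
$\delta'=\delta+2v\neq\pm\delta$ with $v$ integral. Then
$\langle\delta,v\rangle=-\langle v,v\rangle$ is even, so
$\langle\delta,\delta'\rangle\equiv2\pmod 4$. In particular
$|\langle\delta,\delta'\rangle|\geq2$. So the plane spanned by $\delta$ and
$\delta'$ contains infinitely many roots, and it either has signature $(1,1)$ or
is negative semidefinite with one-dimensional radical. In both cases its
orthogonal complement in $\kappa^\perp$ contains positive classes.

For a generic such class $\xi$, the set $\Delta_{\kappa,\xi}$ consists of the
roots in this plane. Then $W$ is infinite dihedral and $B$ is free of rank two.
The group $P$ is a non-trivial normal subgroup of infinite index in $B$, so it
is free of infinite rank. The map
$\pi_1(M_\kappa)\to\pi_1(M_{\kappa,\xi})\cong P$ is onto, because the two spaces
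differ by a locally finite union of submanifolds of real codimension two. By
Theorem~\ref{t:main}(a), it factors through the image of $\mu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{At} M.~Atiyah, On analytic surfaces with double points,
\emph{Proc. Roy. Soc. London Ser. A} 247 (1958).

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven,
\emph{Compact Complex Surfaces}, 2nd ed., Springer, 2004.

\bibitem{BKT} P.~Baumann, J.~Kamnitzer and P.~Tingley, Affine
Mirkovi\'c--Vilonen polytopes, \emph{Publ. Math. IH\'ES} 120 (2014).

\bibitem{BB} A.~Bayer and T.~Bridgeland, Derived automorphism groups of K3
surfaces of Picard rank 1, \emph{Duke Math. J.} 166 (2017).

\bibitem{BT} C.~Brav and H.~Thomas, Braid groups and Kleinian singularities,
\emph{Math. Ann.} 351 (2011).

\bibitem{Br} E.~Brieskorn, Die Fundamentalgruppe des Raumes der regul\"aren
Orbits einer endlichen komplexen Spiegelungsgruppe, \emph{Invent. Math.} 12
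(1971).

\bibitem{BS} E.~Brieskorn and K.~Saito, Artin-Gruppen und Coxeter-Gruppen,
\emph{Invent. Math.} 17 (1972).

\bibitem{BW} D.~Burns and J.~Wahl, Local contributions to global deformations
of surfaces, \emph{Invent. Math.} 26 (1974).

\bibitem{FLL} Y.-W.~Fan, T.-J.~Lee and C.~Li, Contractibility of stability
spaces of K3 categories I: A convexity criterion, arXiv:2612.42107.

\bibitem{HW} W.~Hara and M.~Wemyss, Spherical and semibrick classifications,
arXiv:2205.11552.

\bibitem{Huy} D.~Huybrechts, \emph{Lectures on K3 Surfaces}, Cambridge
University Press, 2016.

\bibitem{IUU} A.~Ishii, K.~Ueda and H.~Uehara, Stability conditions on
$A_n$-singularities, \emph{J. Differential Geom.} 84 (2010).

\bibitem{Kac} V.~Kac, \emph{Infinite Dimensional Lie Algebras}, 3rd ed.,
Cambridge University Press, 1990.

\bibitem{KT} R.~Kobayashi and A.~Todorov, Polarized period map for generalized
K3 surfaces and the moduli of Einstein metrics, \emph{T\^ohoku Math. J.} 39
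(1987).

\bibitem{KY} S.~Koenig and D.~Yang, Silting objects, simple-minded collections,
t-structures and co-t-structures for finite-dimensional algebras,
\emph{Doc. Math.} 19 (2014).

\bibitem{vdL} H.~van der Lek, \emph{The homotopy type of complex hyperplane
complements}, thesis, Nijmegen, 1983.

\bibitem{McL} R.~McLean, Deformations of calibrated submanifolds,
\emph{Comm. Anal. Geom.} 6 (1998).

\bibitem{ME} J.~Mu\~noz-Ech\'aniz, Configurations of Lagrangian spheres in K3
surfaces, arXiv:2507.15039.

\bibitem{Oh} Y.-G.~Oh, Seidel's long exact sequence on Calabi--Yau manifolds,
\emph{Kyoto J. Math.} 51 (2011).

\bibitem{OAI} OpenAI, Harmonic heights and the Artin $K(\pi,1)$ conjecture,
preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Sei-G} P.~Seidel, Graded Lagrangian submanifolds,
\emph{Bull. Soc. Math. France} 128 (2000).

\bibitem{Sei-E} P.~Seidel, A long exact sequence for symplectic Floer
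cohomology, \emph{Topology} 42 (2003).

\bibitem{Sei-L} P.~Seidel, Lectures on four-dimensional Dehn twists, in
\emph{Symplectic 4-Manifolds and Algebraic Surfaces}, Lecture Notes in Math.
1938, Springer, 2008.

\bibitem{Sei-Q} P.~Seidel, Homological mirror symmetry for the quartic surface,
\emph{Mem. Amer. Math. Soc.} 236 (2015).

\bibitem{ST} P.~Seidel and R.~Thomas, Braid group actions on derived categories
of coherent sheaves, \emph{Duke Math. J.} 108 (2001).

\bibitem{SS} N.~Sheridan and I.~Smith, Symplectic topology of K3 surfaces via
mirror symmetry, \emph{J. Amer. Math. Soc.} 33 (2020).

\bibitem{Smi} G.~Smirnov, Symplectic mapping class groups of K3 surfaces and
Seiberg--Witten invariants, \emph{Geom. Funct. Anal.} 32 (2022);
arXiv:2102.10811.

\bibitem{Vey} J.~Vey, Sur le lemme de Morse, \emph{Invent. Math.} 40 (1977).

\end{thebibliography}

\end{document}
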